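\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\mz}{\mathbb Z}
\newcommand{\mr}{\mathbb R}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\be}{\mathbf e}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\theoremstyle{plain}
\newtheorem{mytheo}{Theorem}[section]
\newtheorem{myprop}[mytheo]{Proposition}
\newtheorem{mylemma}[mytheo]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We bound the mass that a linear combination of self-dual cusp forms on $GL_{2n+1}$ can place on lattices with short vectors. We deduce that for every $n$ the spectral large sieve constant of $Sp_{2n}(\mz)$ has exact order $N+T^{n^2+n}N^{1/2}$, up to $T^{\varepsilon}$, once a proportion $O(T^{-\delta})$ of the forms is discarded.
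\end{abstract}

\title{Lattice points and the spectral large sieve for $Sp_{2n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Let $\cG$ be a finite family of automorphic forms, with $L$-functions $\sum_m\lambda_f(m)m^{-s}$. The orthogonality of the sequences $\lambda_f$ is measured by the large sieve constant
\[
\Delta(\cG,N)=\max_{\|a\|=1}\sum_{f\in\cG}\Big|\sum_{m\le N}a_m\lambda_f(m)\Big|^2,\qquad \|a\|^2=\sum_m|a_m|^2.
\]
For Dirichlet characters, and for Maass forms on $SL_2(\mz)$ by a theorem of Iwaniec \cite{Iw}, this is essentially $|\cG|+N$. See \cite[Chapter 7]{IK} for these results and their uses.

Two methods have been used in higher rank. The first is the Kuznetsov formula, applied on $GL_3$ by Blomer \cite{Bl2}, Young \cite{Y1}, and Blomer and Buttcane \cite{BB}, and on $GSp_4$ by Comtat, Lesesvre and Man \cite{CLM}. It is at its best for short sums. The second is duality together with Rankin--Selberg theory, introduced by Duke and Kowalski \cite{DK} and developed in \cite{TZ,PT}. It is at its best for very long sums. Young \cite{Y2} combined the two on $GL_3$. In general they leave a wide range of $N$ in which the size of $\Delta$ is unknown, and this range grows with the rank.

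Our goal is to find that size for the symplectic groups. Fix $n\ge1$ and put
\[
d=2n+1,\qquad D=n^2+n.
\]
Let $\cS(T)$ be an orthonormal basis of the Hecke--Maass cusp forms $\phi_j$ for $Sp_{2n}(\mz)$ with spectral parameter in $i\mr^n$ of length at most $T$. The Weyl law gives $|\cS(T)|\asymp T^D$. We write $\lambda_j(m)$ for the coefficients of the standard $L$-function of $\phi_j$, which has degree $d$. Implied constants may depend on $n$ and on the parameters $\varepsilon,\eta,B$ below.

\begin{mytheo}\label{thm:Sp}
There is $\delta=\delta(n)>0$ such that the following hold for all $\varepsilon,B>0$ and all sufficiently large $T$.
\begin{enumerate}
\item[(i)] There is a set $\mathcal E\subset\cS(T)$ with $|\mathcal E|\ll T^{D-\delta}$ such that, for all $N\ge1$,
\begin{equation}\label{eq:main}
\Delta(\cS(T)\setminus\mathcal E,N)\ll T^{\varepsilon}\big(N+T^{D}N^{1/2}\big).
\end{equation}
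\item[(ii)] If $\cG$ contains at least half of the elements of $\cS(T)$, then for $1\le N\le T^B$,
\[
\Delta(\cG,N)\gg T^{-\varepsilon}\big(N+T^{D}N^{1/2}\big).
\]
\end{enumerate}
\end{mytheo}

The strongest general bound is that of Pascadi and Thorner \cite[Theorem 1.1]{PT}. The Rankin--Selberg conductors here are $O(T^{4D})$, so for the forms with cuspidal transfer to $GL_d$ it reads
\[
\Delta\ll (NT)^{\varepsilon}(N+T^{3D}).
\]
This is nontrivial only for $N>T^{2D}$, and optimal for $N\ge T^{3D}$. The bound \eqref{eq:main} is sharp at every polynomial length, and at $N=T^{2D}$ it saves the full size of the family. It is also what duality would give under the Lindel\"of hypothesis for all the Rankin--Selberg $L$-functions of pairs of these forms. The case $n=1$ is the symmetric square family, studied by Young \cite{Y3}, who showed that the most optimistic large sieve bound fails for it.

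The upper bound is proved on $GL_d$, where it applies to any archimedean type. For $T\ge2$ let $\cF(T)$ be the set of self-dual cuspidal representations $\pi$ of $GL_d$ over $\mathbb Q$ that are unramified at every prime and whose infinitesimal character $(\mu_1,\dots,\mu_d)$ satisfies $|\mu_j|\le T$. Put $R_\pi=\mathrm{Res}_{s=1}L(s,\pi\times\pi)$. Let $t_\pi(p^k)$ be the sum of the $k$-th powers of the Satake parameters at $p$, which is a real number. For $0<\eta\le1$ let $\cF_\eta(T)$ consist of those $\pi\in\cF(T)$ with
\begin{equation}\label{eq:regular}
\Psi_\pi(P):=\sum_{\ell\le P}\Lambda(\ell)\,t_\pi(\ell)^2\ \ge\ \frac P2,\qquad P=T^{\eta}.
\end{equation}
The expected size of $\Psi_\pi(P)$ is $P$.

\begin{mytheo}\label{thm:GL}
For all $N\ge1$ and all complex numbers $a_m$,
\[
\sum_{\pi\in\cF_\eta(T)}\frac1{R_\pi}\Big|\sum_{m\le N}a_m\lambda_\pi(m)\Big|^2\ll T^{3\eta}\big(N+T^DN^{1/2}\big)\|a\|^2 .
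\]
\end{mytheo}

No Kloosterman sums enter the proof. Let $\mathcal X=SL_d(\mz)\backslash SL_d(\mr)$ be the space of unimodular lattices $L\subset\mr^d$. The smooth vectors of $\pi$ fixed by $GL_d(\widehat\mz)$ form a space $V_\pi$ of functions on $\mathcal X$. Our main technical result is

\begin{mytheo}\label{thm:mass}
Let $f\in\bigoplus_{\pi\in\cF_\eta(T)}V_\pi$, and let $\mathcal C\subset\mr^d$ be a convex body symmetric about the origin. Then
\[
\int_{\mathcal X}|f(L)|^2\ \#\{v\in L\cap\mathcal C:v\ne0\}\,dL\ll T^{3\eta}\big(\vol(\mathcal C)^{1/2}+\vol(\mathcal C)\big)\|f\|^2 .
\]
\end{mytheo}

Remarks. Theorems \ref{thm:GL} and \ref{thm:mass} are unconditional. In particular they use no form of the Ramanujan conjecture. Theorem \ref{thm:Sp}(i) relies in addition on Arthur's classification \cite{Ar}.

We are not able to remove the set $\mathcal E$. It consists of the forms without a cuspidal transfer and of those violating \eqref{eq:regular}. By the explicit formula, a zero-free strip of any fixed width for the functions $L(s,\pi\times\pi)$ would give $\cF_\eta(T)=\cF(T)$ for large $T$. We also prove nothing in even degree, for a reason explained in Section \ref{sec:heur}.

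Several ingredients have precedents. Blomer \cite{Bl1} used the Rankin--Selberg integral to prove mean value theorems on $GL_n$. Heath-Brown \cite{HB} and Young \cite{Y2} compare large sieve constants at different lengths. Soundararajan \cite{So} used Hecke relations to prevent escape of mass for a single form on $GL_2$. The height functions in Lemma \ref{lem:lattice} are familiar from Eskin, Margulis and Mozes \cite{EMM}. Test vectors are specified in the Kirillov model as in Jana and Nelson \cite{JN}, and our estimate for them is a quantitative version of an argument of Kostant \cite{Ko}. The step that appears to be new is to play the Hecke relations against the possible growth exponents of a lattice point count.

\section{Heuristic remarks}\label{sec:heur}
This section is informal and is not used in the proofs.

\subsection{On Theorem \ref{thm:mass}}
Let $M(x)$ be the largest value of the integral in Theorem \ref{thm:mass} when $\|f\|=1$ and $\mathcal C$ is a ball of radius $x^{1/d}$. By the geometry of numbers, $1+M(x)$ is comparable to a sum $\sum_{k=0}^dc_kx^{k/d}$. Here $c_k$ is large when some $f$ puts too much mass on lattices with a dense sublattice of rank $k$. Passing to the dual lattice gives $c_k\asymp c_{d-k}$. So if any $c_k$ is large, then just below $x=1$ the function $M(x)$ grows no faster than $x^{n/d}$.

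On the other hand, $\sum_{p\le P}\lambda_\pi(p)^2$ is large and positive for all our $\pi$ at once. It therefore serves as a common amplifier, and it forces $M(x)$ to grow at least like $x^{1/2}$. Since $n/d<1/2$, no $c_k$ can be large.

In even degree the exponent $1/2$ is itself of the form $k/d$, and no contradiction results. For $d=2$ the conclusion should indeed fail. A Poincar\'e series built from forms of spectral parameter about $T$ can live at height about $T$, where a lattice has about $T^{1/2}$ points in the unit disc.

\subsection{On Theorem \ref{thm:GL}}
The dual of the large sieve inequality bounds the mass of a suitable $f$ on a piece of an orbit of the mirabolic subgroup. Suppose that $f$ is essentially constant on a transversal box of volume $1/\mathcal A$, with the appropriate normalization. Then Theorem \ref{thm:mass} gives the bound $N+(\mathcal AN)^{1/2}$. Without any symmetry one obtains $\mathcal A=T^{2D+n}$, which is the size of the full family on $GL_d$.

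Self-duality makes the Casimir eigenvalues of odd order small. This lets us choose vectors that are almost invariant under a neighbourhood of the identity in $GL_{n+1}\times GL_n$, a subgroup familiar from the theory of linear periods. We can then lengthen $n$ sides of the box by a factor $T$, and we reach $\mathcal A=T^{2D}$.

\section{Preliminary arithmetical results}
Each $\pi\in\cF(T)$ has trivial central character, because there is no nontrivial quadratic character unramified at every prime. Let $\fm=(\fm_p)_p$ run over families of partitions with at most $d$ parts, almost all of them empty. Put
\[
|\fm|=\prod_pp^{\,\mathrm{size}(\fm_p)},\qquad s_\pi(\fm)=\prod_ps_{\fm_p}(\alpha_\pi(p)),
\]
where $s_{\fm_p}$ is the Schur polynomial and $\alpha_\pi(p)$ is the Satake parameter. These numbers are real. When every $\fm_p$ has at most one part we have $s_\pi(\fm)=\lambda_\pi(|\fm|)$. By Cauchy's identity,
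\[
L(s,\pi\times\pi')=\sum_\fm s_\pi(\fm)s_{\pi'}(\fm)|\fm|^{-s}.
\]

We first record the usual consequence of duality. Its quality does not matter.

\begin{mylemma}\label{lem:long}
There is $A=A(n)\ge1$ such that, for all complex numbers $b_\pi$,
\[
\sum_{|\fm|\le Y}\Big|\sum_{\pi\in\cF(T)}b_\pi s_\pi(\fm)\Big|^2\ll
\sum_\pi R_\pi|b_\pi|^2\cdot
\begin{cases}Y,&Y\ge T^A,\\ T^AY,&Y>0.\end{cases}
\]
\end{mylemma}
\begin{proof}
The sum is empty if $Y<1$. For $\pi,\pi'\in\cF(T)$ the function $L(s,\pi\times\pi')$ is holomorphic, apart from a simple pole at $s=1$ when $\pi=\pi'$ \cite{JS,MW}. The convexity bound shows that $(s-1)L(s,\pi\times\pi')\ll(T+|s|)^{O(1)}$ for $\frac12\le\mathrm{Re}(s)\le2$. We also have $R_\pi\gg T^{-O(1)}$ by \cite{Br}, and $|\cF(T)|\ll T^{O(1)}$ by \cite[Theorem A.1]{BTZ}.

Majorize the cutoff by $e^{1-|\fm|/Y}$, open the square, apply Mellin inversion, and move the contour to $\mathrm{Re}(s)=\frac12$. This gives the bound $(Y+T^{O(1)}Y^{1/2})\sum_\pi R_\pi|b_\pi|^2$, which suffices.
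\end{proof}

\begin{mylemma}\label{lem:hecke}
For each prime power $\ell$ there are integers $c_\ell(\fm,\fn)$, independent of $\pi$ and vanishing unless $|\fn|=\ell^2|\fm|$, such that
\[
t_\pi(\ell)^2s_\pi(\fm)=\sum_\fn c_\ell(\fm,\fn)s_\pi(\fn),\qquad
\sum_\fn|c_\ell(\fm,\fn)|\le d^2,\qquad\sum_\fm|c_\ell(\fm,\fn)|\le d^2 .
\]
\end{mylemma}
\begin{proof}
Write $s_\kappa=\mathsf a_{\kappa+\rho}/\mathsf a_\rho$, where $\mathsf a_\beta=\det(x_i^{\beta_j})$ and $\rho=(d-1,\dots,1,0)$. Then
\[
(x_1^k+\dots+x_d^k)\,\mathsf a_{\kappa+\rho}=\sum_{j=1}^d\mathsf a_{\kappa+\rho+ke_j}.
\]
Each term on the right is $0$ or $\pm\mathsf a_{\nu+\rho}$, where $\nu$ is a partition whose size exceeds that of $\kappa$ by $k$. A given $\nu$ arises from at most $d$ pairs $(\kappa,j)$, since the pair is determined once we know which entry of $\nu+\rho$ was raised. Thus multiplication by $t_\pi(p^k)$ is given by a matrix whose rows and columns have $\ell^1$ norm at most $d$. Take its square.
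\end{proof}

As $d$ is odd, we may identify $G=SL_d(\mr)$ with $PGL_d(\mr)$. Vectors are rows, $g\in G$ corresponds to the lattice $\mz^dg$, and $\be=(0,\dots,0,1)$. We identify $h\in GL_{d-1}(\mr)$ with $\diag(h,1)$. Let $U$ and $U'$ be the upper unipotent subgroups of $GL_d(\mr)$ and $GL_{d-1}(\mr)$, and let $\psi(u)=e(\sum_ju_{j,j+1})$.

For $\phi\in V_\pi$ let $W_\phi$ be its $\psi$-Whittaker coefficient. The map $\phi\mapsto W_\phi$ is a bijection from $V_\pi$ onto the Whittaker model of $\pi_\infty$. For $f=\sum_\pi\phi_\pi$ with $\phi_\pi\in V_\pi$, put
\[
\widehat f(\fm,g)=\sum_\pi s_\pi(\fm)W_{\phi_\pi}(g).
\]

\begin{mylemma}\label{lem:unfold}
With suitable Haar measures, every even Borel function $\Phi\ge0$ on $\mr^d$ satisfies
\begin{equation}\label{eq:unfold}
\int_{\mathcal X}|f(L)|^2\sum_{0\ne v\in L}\Phi(v)\,dL=\sum_\fm\int_{U\backslash G}|\widehat f(\fm,g)|^2\,\Phi(|\fm|^{1/d}\be g)\,dg .
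\end{equation}
Moreover, for $\phi\in V_\pi$,
\begin{equation}\label{eq:norm}
\|\phi\|^2\asymp R_\pi\int_{U\backslash G}|W_\phi(g)|^2\|\be g\|^{-d}dg\asymp R_\pi\int_{U'\backslash GL_{d-1}(\mr)}|W_\phi(h)|^2dh .
\end{equation}
\end{mylemma}
\begin{proof}
Let $\Phi\in C_c^\infty(\mr^d\setminus\{0\})$ be even, and put $\Phi_s(v)=\int_0^\infty\Phi(tv)t^{ds}\,dt/t$. For $\phi\in V_\pi$, $\phi'\in V_{\pi'}$ and $\mathrm{Re}(s)$ large, the Rankin--Selberg identity \cite[\S4]{JS} states that
\[
\int_{\mathcal X}\phi(L)\overline{\phi'(L)}\sum_{0\ne v\in L}\Phi_s(v)\,dL=L(s,\pi\times\pi')\int_{U\backslash G}W_\phi(g)\overline{W_{\phi'}(g)}\,\Phi_s(\be g)\,dg .
\]
Mellin inversion gives \eqref{eq:unfold} for such $\Phi$. Both sides of \eqref{eq:unfold} are positive measures in $\Phi$, so it holds in general.

Taking the residue at $s=1$ with $\Phi$ radial gives the first relation in \eqref{eq:norm}. The second follows from the Iwasawa decomposition, since the last integral in \eqref{eq:norm} is a $G$-invariant norm \cite{Ba}.
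\end{proof}

For $L\in\mathcal X$ with successive minima $l_1\le\dots\le l_d$, let $\beta_k(L)=(l_1\cdots l_k)^{-1}$. In particular $\beta_0=1$. Let $L^*$ be the dual lattice.

\begin{mylemma}\label{lem:lattice}
We have $\beta_k(L^*)\asymp\beta_{d-k}(L)$, and for all $r>0$,
\[
\#\{v\in L:\|v\|\le r\}\asymp\sum_{k=0}^dr^k\beta_k(L).
\]
\end{mylemma}
\begin{proof}
The theorems of Minkowski and Mahler \cite[Chapter VIII]{Ca} give $l_1\cdots l_d\asymp1$ and $l_j(L^*)\,l_{d+1-j}(L)\asymp1$. These imply the first claim. Counting in a reduced basis shows that the number of points is $\asymp\prod_j(1+r/l_j)$, which implies the second.
\end{proof}

Finally we need test vectors. Let $E_{jk}$ be the standard basis of $\mathfrak{gl}_d$, acting by right differentiation. Put
\[
w_{jk}=\begin{cases}1,&j\equiv k\pmod2,\\T,&j\not\equiv k\pmod 2,\end{cases}\qquad Z_{jk}=\frac{E_{jk}}{w_{jk}},\qquad Z_J=\prod_{j\in J}Z_{dj}\quad(J\subset\{1,\dots,d-1\}).
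\]
The factors of $Z_J$ commute. By a theorem of Jacquet \cite{Ja}, every smooth $(U',\psi)$-equivariant function on $GL_{d-1}(\mr)$ with compact support modulo $U'$ is the restriction of $W_\phi$ for some $\phi\in V_\pi$.

\begin{mylemma}\label{lem:vector}
There is a nonzero function $W_0$ of this kind, depending only on $T$, with the following properties. On its support, $|\det h|\asymp T^{nd}$. If $\pi\in\cF(T)$ and $W_\phi$ restricts to $W_0$, with $\phi\in V_\pi$, then for every $J$,
\[
\|Z_J\phi\|^2\ll R_\pi\|W_0\|^2,\qquad\text{where }\ \|W_0\|^2=\int_{U'\backslash GL_{d-1}(\mr)}|W_0(h)|^2dh .
\]
\end{mylemma}

We postpone the proof to Section \ref{sec:vector}.

\section{Proof of Theorem \ref{thm:mass}}
\subsection{Initial reductions}
Let $V=\bigoplus_{\pi\in\cF_\eta(T)}V_\pi$, which we may assume is nonzero. The sum is orthogonal. For $f\in V$ and $x>0$ put
\[
I(f,x)=\int_{\mathcal X}|f(L)|^2\ \#\{0\ne v\in L:\|v\|^d\le x\}\,dL,\qquad M(x)=\sup_{f\in V,\ \|f\|=1}I(f,x).
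\]
By John's theorem, $\mathcal C$ lies in a centred ellipsoid of volume $O(\vol\mathcal C)$. This ellipsoid is a $G$-translate of a ball, and $V$ is stable under $G$. So it suffices to prove
\begin{equation}\label{eq:goal}
M(x)\ll P^3(x^{1/2}+x),\qquad P=T^\eta.
\end{equation}
Put $Y(g)=x\|\be g\|^{-d}$. For $f=\sum\phi_\pi$, Lemma \ref{lem:unfold} gives
\begin{gather}
I(f,x)=\int_{U\backslash G}\ \sum_{|\fm|\le Y(g)}|\widehat f(\fm,g)|^2\,dg,\label{eq:I}\\
\int_{U\backslash G}Y(g)\sum_\pi R_\pi|W_{\phi_\pi}(g)|^2\,dg\asymp x\|f\|^2.\label{eq:Y}
\end{gather}
Apply Lemma \ref{lem:long} for each $g$, with $b_\pi=W_{\phi_\pi}(g)$. This yields
\begin{equation}\label{eq:apriori}
M(x)\ll T^Ax .
\end{equation}
In particular $M(x)$ is finite, and we may assume that $T$ is large in terms of $n$ and $\eta$.

\subsection{Amplification}
\begin{myprop}\label{prop:amp}
There is a number $\mathcal L\asymp\log T$ such that, for all $x>0$,
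\[
M(x)\le\frac{\mathcal L}{P}\,M(P^2x)+\mathcal Lx .
\]
\end{myprop}
\begin{proof}
Let $f=\sum\phi_\pi\in V$ have norm $1$, and put $f'=\sum\Psi_\pi(P)^{-1}\phi_\pi$. By \eqref{eq:regular}, $\|f'\|\le2/P$. Lemma \ref{lem:hecke} gives
\[
\widehat f(\fm,g)=\sum_{\ell\le P}\Lambda(\ell)\sum_\fn c_\ell(\fm,\fn)\widehat{f'}(\fn,g).
\]
By Cauchy's inequality and Chebyshev's bound,
\[
|\widehat f(\fm,g)|^2\ll P\sum_{\ell\le P}\Lambda(\ell)\sum_\fn|c_\ell(\fm,\fn)|\,|\widehat{f'}(\fn,g)|^2 .
\]
We sum this over $|\fm|\le Y$. Only those $\ell$ that divide $|\fn|$ contribute, and the sum of $\Lambda(\ell)$ over them is at most $\log|\fn|$. Hence, for $Y\le T^A$,
\[
\sum_{|\fm|\le Y}|\widehat f(\fm,g)|^2\ll P\log T\sum_{|\fn|\le P^2Y}|\widehat{f'}(\fn,g)|^2 .
\]
The part of \eqref{eq:I} with $Y(g)\le T^A$ is therefore
\[
\ll P(\log T)\,I(f',P^2x)\ll P^{-1}(\log T)M(P^2x).
\]
The part with $Y(g)>T^A$ is $O(x)$, by the first bound of Lemma \ref{lem:long} and \eqref{eq:Y}.
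\end{proof}

\subsection{Large volume}
\begin{myprop}\label{prop:unit}
For $x\ge1$ we have $M(x)\ll Px$.
\end{myprop}
\begin{proof}
For $0\le k\le d$ put
\[
c_k=\sup_{f\in V,\ \|f\|=1}\int_{\mathcal X}|f(L)|^2\beta_k(L)\,dL,\qquad c=\max_kc_k .
\]
By Lemma \ref{lem:lattice},
\begin{equation}\label{eq:poly}
1+M(x)\asymp\sum_{k=0}^dc_kx^{k/d}\qquad(x>0).
\end{equation}
Thus $c$ is finite and $M(1)\ll c$. It suffices to show that $c\ll P$.

The involution $g\mapsto{}^tg^{-1}$ carries $\pi$ to its contragredient. By self-duality and multiplicity one, the function $L\mapsto f(L^*)$ lies in $V$ whenever $f$ does, and it has the same norm. Lemma \ref{lem:lattice} now gives $c_k\asymp c_{d-k}$. Since $d=2n+1$, there is some $k\le n$ with $c_k\gg c$.

Take $x=P^{-2}$ in \eqref{eq:poly} and in Proposition \ref{prop:amp}. As $2n/d=1-1/d$, we obtain
\[
c\,P^{-1+1/d}\ll c_kP^{-2k/d}\ll1+M(P^{-2})\ll1+\frac{\mathcal L}{P}\,c .
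\]
For large $T$ the last term is absorbed by the left side, because $\mathcal L=o(P^{1/d})$. Hence $c\ll P$.
\end{proof}

\subsection{Small volume}
It remains to prove \eqref{eq:goal} for $x<1$. If $x<T^{-2A}$, it follows from \eqref{eq:apriori}. Otherwise put $u(x)=M(x)x^{-1/2}$. Proposition \ref{prop:amp} gives
\[
u(x)\le\mathcal L\,u(P^2x)+\mathcal L\qquad(x<1).
\]
After at most $A/\eta+1$ applications the argument of $u$ lies in $[1,P^2)$. There $u\ll P^2$ by Proposition \ref{prop:unit}. Therefore $u(x)\ll\mathcal L^{A/\eta+1}P^2\ll P^3$, and Theorem \ref{thm:mass} is proved.

\section{Proof of Theorem \ref{thm:GL}}
By the duality principle, it is enough to show that for all complex numbers $b_\pi$,
\begin{equation}\label{eq:dual}
\Sigma:=\sum_{|\fm|\le N}\Big|\sum_{\pi\in\cF_\eta(T)}b_\pi s_\pi(\fm)\Big|^2\ll P^3\big(N+T^DN^{1/2}\big)\sum_\pi R_\pi|b_\pi|^2 .
\end{equation}
Choose $\phi_\pi\in V_\pi$ whose Whittaker function restricts to the function $W_0$ of Lemma \ref{lem:vector}. Put $f=\sum b_\pi\phi_\pi$ and $f_J=Z_Jf$. Then
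\begin{equation}\label{eq:fJ}
\widehat f(\fm,h)=W_0(h)\sum_\pi b_\pi s_\pi(\fm),\qquad\|f_J\|^2\ll\|W_0\|^2\sum_\pi R_\pi|b_\pi|^2 .
\end{equation}

For $y\in\mr^{d-1}$ let $\bar u(y)=1+\sum_{j<d}y_jZ_{dj}$. These matrices form an abelian group, and differentiation in $y_j$ corresponds to the action of $Z_{dj}$. Applying the inequality $|F(0)|^2\ll\int_0^1(|F|^2+|F'|^2)$ in each variable gives
\[
|\widehat f(\fm,h)|^2\ll\sum_J\int_{[0,1]^{d-1}}|\widehat{f_J}(\fm,h\bar u(y))|^2dy .
\]
Let $\Omega\subset U'\backslash GL_{d-1}(\mr)$ be the support of $|W_0|$. Integrating over $\Omega$ and summing over $\fm$, we get
\begin{equation}\label{eq:sob}
\|W_0\|^2\,\Sigma\ll\sum_J\sum_{|\fm|\le N}\int_\Omega\int_{[0,1]^{d-1}}|\widehat{f_J}(\fm,h\bar u(y))|^2\,dy\,dh .
\end{equation}

We compare this with \eqref{eq:unfold}. The pairs $(h,y)$ are coordinates on an open subset of $U\backslash G$. Exactly $n$ of the weights $w_{dj}$ equal $T$, so in these coordinates $dg$ is a constant multiple of $T^{-n}|\det h|^{-1}dh\,dy$. On $\Omega$ this density is $\asymp T^{-n-nd}=T^{-2D}$. The element $g\in G$ representing $h\bar u(y)$ has last row
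\[
\be g=(\det h)^{-1/d}\big(y_1/w_{d1},\dots,y_{d-1}/w_{d,d-1},1\big).
\]
So for all $\fm,h,y$ occurring in \eqref{eq:sob}, the vector $|\fm|^{1/d}\be g$ lies in a box
\[
\mathcal C=\{v\in\mr^d:|v_j|\le r/w_{dj}\ \text{ for }1\le j\le d\},\qquad r^d\asymp NT^{-nd}.
\]
This box has volume $\asymp NT^{-2D}$. By \eqref{eq:unfold} and Theorem \ref{thm:mass},
\begin{align*}
\|W_0\|^2\,\Sigma&\ll T^{2D}\sum_J\int_{\mathcal X}|f_J(L)|^2\ \#\{v\in L\cap\mathcal C:v\ne0\}\,dL\\
&\ll P^3\big(T^DN^{1/2}+N\big)\sum_J\|f_J\|^2 .
\end{align*}
Together with \eqref{eq:fJ}, this proves \eqref{eq:dual}.

\section{Bounds on $Z_J\phi$}\label{sec:vector}
We now prove Lemma \ref{lem:vector}. The plan is to use the Casimir equations to replace derivatives in the directions $Z_{dj}$ by derivatives along $GL_{d-1}$, while keeping track of powers of $T$.

\subsection{Notation}
Let $\mathbf a=\diag(T^{d-1},\dots,T,1)$. Let $\mathcal W$ be the space of functions $F(g)=W(\mathbf ag)$, with $W$ in the Whittaker model of $\pi_\infty$. For $X,X'$ in the enveloping algebra of $\mathfrak{gl}_d$, write $X\equiv X'$ if $(XF)(1)=(X'F)(1)$ for all $F\in\mathcal W$. Since $\mathcal W$ is stable under differentiation, such a congruence may be multiplied on the right by any element. With $\omega=2\pi\sqrt{-1}$, the equivariance of $F$ under $U$ gives
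\begin{equation}\label{eq:upper}
Z_{j,j+1}\equiv\omega,\qquad Z_{jk}\equiv0\quad(k\ge j+2).
\end{equation}

By a \emph{bounded combination} we mean a linear combination of monomials of length $O(1)$ in the $Z_{jk}$, with coefficients $O(1)$ uniformly in $T$ and $\pi$. The matrix product of $Z_{jk}$ and $Z_{kl}$ is either $Z_{jl}$ or $T^{-2}Z_{jl}$. Hence the structure constants of $\mathfrak{gl}_d$ in the basis $Z_{jk}$ are bounded, both as an associative algebra and as a Lie algebra.

Give $Z_{jk}$ the \emph{degree} $1+j-k$, and extend the degree additively to monomials. Call $Z_{jk}$ \emph{lower} if $j\ge k$, that is, if its degree is positive. Replacing two adjacent factors by their commutator lowers both the degree and the length of a monomial by one.

\subsection{Upper triangular factors}
If a monomial has a factor that is not lower, commute that factor to the left and apply \eqref{eq:upper}. A factor of degree $0$ is then replaced by $\omega$, and a factor of negative degree gives $0$. By induction on the length, a monomial of degree $K$ and bounded length is congruent to a bounded combination of monomials in lower generators, of degree at most $K$. Every term that involved a commutator has degree less than $K$.

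\subsection{The Casimir relations}
For $1\le r\le d$ the element
\[
C_r=\sum_{j_1,\dots,j_r}E_{j_1j_2}E_{j_2j_3}\cdots E_{j_rj_1}
\]
is central. It acts on $\pi_\infty$ by a polynomial in $\mu$ with leading term $\pm\sum_j\mu_j^r$. By self-duality the multiset $\{\mu_j\}$ is stable under negation, so the leading term vanishes for odd $r$. Putting $r'=2\lfloor r/2\rfloor$, we see that $T^{-r'}C_r$ acts by a scalar of size $O(1)$.

A closed path of indices changes parity an even number of times. So each monomial in $C_r$ has at most $r'$ factors of weight $T$. It follows that $T^{-r'}C_r$ is a bounded combination of monomials of degree $r$.

Apply the reduction of the previous subsection to $T^{-r'}C_r$. In the result, a generator of degree $r$ can occur only as a monomial on its own, and only in a term that involved no commutator. Such a term comes from a monomial with one factor $E_{j,j-r+1}$ and $r-1$ superdiagonal factors. For each $j$ with $r\le j\le d$ there are $r$ of these monomials, and in each of them the product of the weights is exactly $T^{r'}$. Therefore
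\begin{equation}\label{eq:casimir}
r\omega^{r-1}\sum_{j=r}^dZ_{j,j-r+1}\equiv Q_r,
\end{equation}
where $Q_r$ is a bounded combination of monomials of degree at most $r$, in lower generators each of degree less than $r$.

\subsection{The last row}
\begin{mylemma}\label{lem:reduce}
Every monomial of bounded length is congruent to a bounded combination of monomials in the generators $Z_{jk}$ with $k\le j<d$.
\end{mylemma}
\begin{proof}
We may assume that all the factors are lower. We use induction on the degree, and then on the sum $\sigma$ of the squares of the degrees of the factors from the last row.

Suppose that there is a factor $Z_{d,d-r+1}$. Commute it to the left. The extra terms are monomials in lower generators of smaller degree. Now eliminate this factor by \eqref{eq:casimir}. The degree does not increase. The factor is replaced by products whose last-row factors have degrees $r_i<r$ with $\sum r_i\le r$. Then $\sum r_i^2<r^2$, so $\sigma$ decreases. The process stops after a bounded number of steps.
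\end{proof}

\subsection{Conclusion}
For $x=(x_{jk})_{k\le j<d}$ put $b(x)=1+\sum x_{jk}Z_{jk}$, and let $\mathcal B$ be the box $|x_{jk}|\le\frac12$. Fix a nonzero smooth function $\chi$ supported in $\mathcal B$, independent of $T$. Define
\[
W_0(u\,\mathbf a\,b(x))=\psi(u)\chi(x)\qquad(u\in U',\ x\in\mathcal B),
\]
and let $W_0=0$ elsewhere on $GL_{d-1}(\mr)$. Multiplication embeds the product of $U'$ and the lower triangular group as an open set, so $W_0$ is well defined and smooth. On its support, $|\det h|\asymp\det\mathbf a=T^{nd}$.

Let $W=W_\phi$ restrict to $W_0$, and put $F(g)=W(\mathbf ag)$. For $h\in GL_{d-1}(\mr)$ the function $F_h(g)=F(gh)$ lies in $\mathcal W$, and
\[
(Z_JW)(\mathbf ah)=\big((\Ad(h)Z_J)F_h\big)(1).
\]
By Lemma \ref{lem:reduce}, the right side is a linear combination of derivatives
\begin{equation}\label{eq:deriv}
\frac{\partial^q}{\partial t_1\cdots\partial t_q}\Big|_{t=0}W_0\big(\mathbf a\,e^{t_1X_1}\cdots e^{t_qX_q}h\big),
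\end{equation}
where each $X_i$ is one of the $Z_{jk}$ with $k\le j<d$. In particular $Z_JW$ vanishes on $GL_{d-1}(\mr)$ outside the support of $W_0$.

Now let $h=b(x)$ with $x\in\mathcal B$. Both $h$ and $h^{-1}$ have bounded coordinates in the basis $Z_{jk}$. Hence $\Ad(h)Z_J$ is a bounded combination, and the derivatives \eqref{eq:deriv} occur with bounded coefficients. Also $e^{t_1X_1}\cdots e^{t_qX_q}b(x)=b(x(t))$, where $x(t)$ has bounded derivatives at $t=0$. So \eqref{eq:deriv} is $O(1)$, and
\[
(Z_JW)(\mathbf a\,b(x))\ll1\qquad(x\in\mathcal B).
\]
In the coordinates $x\in\mathcal B$, the measure $dh$ is comparable to $c(T)\,dx$ for a constant $c(T)$. Thus $\int|Z_JW(h)|^2dh\ll c(T)\ll\|W_0\|^2$. Lemma \ref{lem:vector} follows from \eqref{eq:norm}.

\section{Spectral summation formula}
We return to $Sp_{2n}$. Let $\tau$ be an element of the spherical Hecke algebra at the finite places, with $Sp_{2n}(\widehat\mz)$ given volume one. Let $\widehat\tau(\phi_j)$ be its eigenvalue on $\phi_j$. Finis and Matz \cite[Theorem 1.1, and the remark following Theorem 1.2]{FM} prove that $|\cS(T)|\asymp T^D$ for large $T$, and that
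\begin{equation}\label{eq:FM}
\sum_{\phi_j\in\cS(T)}\widehat\tau(\phi_j)=|\cS(T)|\,\tau(1)+O\big(\|\tau\|_1T^{D-1/3}\big).
\end{equation}
Here $\tau(1)$ is the integral of $\widehat\tau$ against the product of the local Plancherel measures.

\begin{mylemma}\label{lem:conc}
Let $X_p(\phi_j)$ denote either $\lambda_j(p)^2$ or $\lambda_j(p^2)$. Let $k\ge1$ be an integer, let $Z\ge2$ satisfy $Z^{(12n+6)k}\le T$, and let $0\le\gamma_p\le1$. Then
\[
\#\Big\{\phi_j\in\cS(T):\Big|\sum_{p\le Z}\gamma_p\big(X_p(\phi_j)-1\big)\Big|\ge Z^{3/4}\Big\}\ll_kT^DZ^{-k/2}.
\]
\end{mylemma}
\begin{proof}
The real number $X_p$ is the trace of the Satake parameter in the tensor square, or in the symmetric square, of the standard representation of $SO_d(\mathbb C)$. Each of these contains the trivial representation exactly once. By Macdonald's formula, the Plancherel measure has density $1+O(1/p)$ with respect to the Sato--Tate measure. So under the product measure the $X_p$ are bounded independent random variables of mean $1+O(1/p)$. The $2k$-th moment of $\sum_{p\le Z}\gamma_p(X_p-1)$ is therefore $O_k(Z^k)$.

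The Hecke operator with eigenvalue $X_p$ is a nonnegative function (see \cite{Gr}). Its $L^1$ norm is thus its eigenvalue on the trivial representation, which is $O(p^{2n})$. Hence the operator corresponding to the $2k$-th power of our sum has $L^1$ norm $\ll_kZ^{(4n+2)k}\le T^{1/3}$. By \eqref{eq:FM}, the sum of these $2k$-th powers over $\cS(T)$ is $O_k(T^DZ^k)$. Now apply Markov's inequality.
\end{proof}

\begin{mylemma}\label{lem:transfer}
For all but $O(T^{n^2})$ forms $\phi_j\in\cS(T)$ there is $\pi_j\in\cF(T)$ with $\lambda_{\pi_j}(m)=\lambda_j(m)$ for all $m$. The map $\phi_j\mapsto\pi_j$ is injective.
\end{mylemma}
\begin{proof}
We use Arthur's classification \cite[Theorems 1.5.1 and 1.5.2]{Ar}, as specialized to level one in \cite[\S4.1]{Ta}. It attaches to $\phi_j$ a parameter $\boxplus_i\pi_i[d_i]$, with the same Satake parameters and infinitesimal character as $\phi_j$. The $\pi_i$ are everywhere unramified self-dual cuspidal representations of $PGL_{n_i}$, they are orthogonal when $d_i$ is odd, and $\sum n_id_i=d$.

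The infinitesimal character is purely imaginary, so no two of its entries differ by $1$. Hence every $d_i=1$, and the archimedean parameter is tempered. The parameter determines the spherical local components of $\phi_j$, and each of these occurs once in its local packet. So by the multiplicity formula a parameter belongs to at most one $\phi_j$.

It remains to count the parameters with more than one summand. We claim that there are $O(T^{\lfloor r^2/4\rfloor})$ possible summands of degree $r$. For $r=1$ there is one. For $r=2$ there are none, since a cuspidal representation of $PGL_2$ is symplectic.

For $r\ge3$, Arthur's theorem shows that the summand is the parameter of a discrete representation of the split group $Sp_{r-1}$ or $SO_r$ that is unramified at all primes. Its archimedean component is a constituent of a unitary principal series, with parameter $O(T)$. It is therefore cuspidal \cite{Wa}, and it contains one of a fixed finite set of $K$-types. The symmetric space has dimension $\lfloor r^2/4\rfloor$, so Donnelly's upper bound for the cuspidal spectrum \cite{Do} proves the claim.

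Finally, $\sum_i\lfloor n_i^2/4\rfloor\le n^2$ for any partition of $2n+1$ with at least two parts.
\end{proof}

\section{Proof of Theorem \ref{thm:Sp}}
For (i), put $\eta=\min(\varepsilon/4,\,1/(12n+6))$ and $P=T^\eta$. Apply Lemma \ref{lem:conc} with
\[
X_p=\lambda_j(p)^2,\qquad Z=P,\qquad\gamma_p=\frac{\log p}{\log P},\qquad k=\Big\lfloor\frac1{(12n+6)\eta}\Big\rfloor .
\]
Then $P^{k/2}\ge T^{\delta}$ with $\delta=1/(48n+24)$. Let $\mathcal E$ consist of the forms counted in that lemma, together with those excluded in Lemma \ref{lem:transfer}. Thus $|\mathcal E|\ll T^{D-\delta}$.

If $\phi_j\notin\mathcal E$ and $T$ is large, the prime number theorem gives
\[
\Psi_{\pi_j}(P)\ge\sum_{p\le P}\lambda_j(p)^2\log p\ge\sum_{p\le P}\log p-P^{3/4}\log P\ge\frac P2 .
\]
So $\pi_j\in\cF_\eta(T)$. By a theorem of Li \cite{Li} we have $R_\pi\ll T^{\eta}$, and \eqref{eq:main} follows from Theorem \ref{thm:GL}.

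For (ii), the sequence supported at $m=1$ shows that $\Delta(\cG,N)\ge|\cG|\gg T^D$. This settles the case $N\le T^\varepsilon$. Suppose that $T^\varepsilon<N\le T^B$, and fix an integer $r\ge(12n+6)B$. For $\nu\in\{1,2\}$ put $Z=N^{1/(\nu r)}$, and for $1\le i\le r$ let $\mathcal P_i$ be the set of primes in $(2^{-i}Z,2^{1-i}Z]$. These sets are disjoint, and
\[
\prod_{i=1}^r|\mathcal P_i|\gg T^{-\varepsilon}N^{1/\nu}.
\]
By Lemma \ref{lem:conc} with $k=1$, all but $o(T^D)$ of the forms in $\cG$ satisfy
\begin{equation}\label{eq:good}
\sum_{p\in\mathcal P_i}\lambda_j(p)^2\ge\tfrac12|\mathcal P_i|,\qquad\sum_{p\in\mathcal P_i}\lambda_j(p^2)\ge\tfrac12|\mathcal P_i|\qquad(1\le i\le r).
\end{equation}

First take $\nu=1$. Choose one form satisfying \eqref{eq:good}, and let $a_m$ be proportional to $\lambda_j(m)$. By multiplicativity,
\[
\Delta(\cG,N)\ge\sum_{m\le N}\lambda_j(m)^2\ge\prod_{i=1}^r\sum_{p\in\mathcal P_i}\lambda_j(p)^2\gg T^{-\varepsilon}N .
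\]
Next take $\nu=2$. Let $a$ be the indicator function of the integers $(p_1\cdots p_r)^2$ with $p_i\in\mathcal P_i$, all of which are at most $N$. Then $\|a\|^2=\prod_i|\mathcal P_i|$, while $\sum_ma_m\lambda_j(m)\gg\prod_i|\mathcal P_i|$ for every form satisfying \eqref{eq:good}. Hence
\[
\Delta(\cG,N)\gg T^D\prod_{i=1}^r|\mathcal P_i|\gg T^{D-\varepsilon}N^{1/2}.
\]
These two bounds prove (ii).

\end{document}
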